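\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,geometry,hyperref}
\hypersetup{colorlinks,linkcolor=blue,citecolor=blue}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\proof{\noindent\mbox{\textbf{Proof.}~~}}
\def\qed{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{\bf\Large On the orbital stability of individual minimizers\\ for a mass constrained problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} {\small
In any dimension $N\ge1$, we study the standing waves of $i\psi_t+\Delta\psi+f(\psi)=0$ that minimize the energy at fixed mass. The Cazenave--Lions argument gives the stability of the set of all minimizers, but not that of a given one. We prove that for every odd $C^1$ nonlinearity with $f'(0)=0$ and the usual growth restriction, there is a countable set of masses outside which each global minimizer is orbitally stable. The same holds for positive local minimizers with positive frequency. No uniqueness, nondegeneracy, analyticity or slope condition is assumed. We also show that exceptional masses do occur. In every dimension we construct a nonlinearity and infinitely many masses for which the minimal energy is negative and achieved, and yet all the global minimizers are orbitally unstable.}

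\section{Introduction}\label{sect:intro}

Let $N\ge1$ and $H^1:=H^1(\R^N,\C)$. Given $m>0$, we consider the problem
\begin{equation}\tag{$\text{Inf}_m$}\label{eq:Inf}
E_m:=\inf_{u\in S_m}I(u),
\end{equation}
where
\[
I(u):=\frac12\int_{\R^N}|\nabla u|^2dx-\int_{\R^N}F(u)\,dx,\qquad S_m:=\{u\in H^1~|~\|u\|_2^2=m\},
\]
and $F(z):=\int_0^{|z|}f(t)\,dt$. Two conditions are imposed on the nonlinearity.
\begin{itemize}
\item[$(f1)$] $f\in C^1(\R,\R)$ is odd and $f'(0)=0$.
\item[$(f2)$] As $t\to\infty$, $f(t)=O(t^{\frac{N+2}{N-2}})$ if $N\ge3$, and $f(t)=o(e^{\alpha t^2})$ for all $\alpha>0$ if $N=2$.
\end{itemize}
We extend $f$ to $\C$ by $f(e^{i\theta}t):=e^{i\theta}f(t)$. A critical point $v$ of $I_{|S_m}$ solves
\begin{equation}\tag{$Q_\mu$}\label{eq:Q}
-\Delta v=f(v)-\mu v,\qquad v\in H^1,
\end{equation}
for some frequency $\mu=\mu(v)$. It is thus a critical point of the action $J_\mu:=I+\frac\mu2\|\cdot\|_2^2$, and $e^{i\mu t}v$ is a standing wave of
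\begin{equation}\label{eq:NLS}
i\psi_t+\Delta\psi+f(\psi)=0 .
\end{equation}

The minimizers of \eqref{eq:Inf} are called energy ground states. For very general nonlinearities of mass subcritical type, Jeanjean and Lu \cite{JL22}, extending \cite{Sh14}, proved that they exist whenever $E_m<0$. They also showed that real minimizers have a sign, are radial and monotone, and are least action solutions of \eqref{eq:Q}. The main reason for seeking energy ground states, however, is that they are expected to be stable.

\begin{definition}\label{def:stab}
Set $d(u,v):=\inf\{\|u-e^{i\theta}v(\cdot-y)\|_{H^1}~|~\theta\in\R,\ y\in\R^N\}$. A solution $v$ of \eqref{eq:Q} is orbitally stable if for every $\eps>0$ there is $\delta>0$ with the following property. Any solution $\psi\in C([0,T),H^1)$ of \eqref{eq:NLS} with constant mass and energy and with $\|\psi(0)-v\|_{H^1}<\delta$ satisfies $d(\psi(t),v)<\eps$ for all $t\in[0,T)$. Otherwise $v$ is orbitally unstable.
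\end{definition}

If $|f'(t)|\le C(1+|t|^\alpha)$ with $(N-2)\alpha<4$, such solutions exist for all initial data, are unique, and are global when they stay bounded in $H^1$, see \cite{C03}.

When minimizing sequences are compact up to translations, the argument of Cazenave and Lions \cite{CL82} shows that the \emph{set} of all energy ground states of mass $m$ is stable. It does not prevent a solution from travelling along this set. For general nonlinearities the following question has therefore remained open.

\medskip
{\bf Problem:} Is each energy ground state orbitally stable?
\medskip

The known positive answers rest on showing that the minimizers are isolated up to the symmetries. For a pure power this follows from uniqueness and scaling \cite{CL82,K89}. The theory of \cite{GSS87} requires a nondegeneracy condition and a slope condition, which have to be verified for each $f$. When $N=1$, the Problem was solved by Garrisi and Georgiev \cite{GG17} under a differential inequality on $F$, and recently by Garrisi and Liang \cite{GL26} for real analytic nonlinearities. When $N\ge2$, results are available for special $f$. For instance, if $f(t)=t^q-t^p$ with $1<q<p$, there are finitely many minimizers up to the symmetries \cite{LRN20}, and only one if $N=3$ and $q\le7/3$ \cite{Luo26}. Hajaiej and Song \cite{HS23} obtain uniqueness, hence stability, for almost every mass, in situations where uniqueness at fixed frequency is already known. But uniqueness of positive solutions at fixed frequency can fail even for a sum of two powers \cite{DPG13}.

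Our first result needs none of this information.

\begin{theorem}\label{thm:stable}
Assume that $N\ge1$ and $f$ satisfies $(f1)$ and $(f2)$. Then there exists an at most countable set $\mathcal E\subset(0,\infty)$ such that the following statements hold for every $m\notin\mathcal E$.
\begin{itemize}
\item[$(i)$] Every energy ground state $v\in S_m$ is orbitally stable.
\item[$(ii)$] Every positive local minimizer $v$ of $I_{|S_m}$ with $\mu(v)>0$ is orbitally stable.
\end{itemize}
\end{theorem}

\begin{remark}
In Item $(ii)$ the local minimum need not be strict modulo the symmetries, and $I$ may be unbounded from below on $S_m$. The result thus applies to local minimizers such as those found in \cite{JJLV22,So20}.
\end{remark}

Our second result shows that the set $\mathcal E$ cannot be removed, nor replaced by a finite set. In particular, the answer to the Problem as stated is negative.

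\begin{theorem}\label{thm:unstable}
For every $N\ge1$ there exist a compactly supported function $f\in C^\infty(\R\setminus\{0\})$ satisfying $(f1)$, equal to a pure power near $0$, and infinitely many masses $m_j$ with the following properties.
\begin{itemize}
\item[$(i)$] $E_{m_j}<0$, and up to phase and translation the energy ground states of mass $m_j$ form an arc $\{v_\mu~|~\mu\in\Lambda_j\}$, where $\Lambda_j$ is a nontrivial compact interval of frequencies.
\item[$(ii)$] Every energy ground state of mass $m_j$ is orbitally unstable.
\end{itemize}
\end{theorem}

\begin{remark}
For $f(t)=|t|^{4/N}t$ and the critical mass, the minimizers are known to be unstable \cite{W83}. There $E_m=0$, compactness fails and solutions blow up. Theorem \ref{thm:unstable} lies instead within the Cazenave--Lions theory: all solutions are global, minimizing sequences are compact up to translations \cite[Remark 1.2]{JL22}, and the set of minimizers is stable.
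\end{remark}

Theorem \ref{thm:stable} also has a consequence for least action solutions. Let $A_\mu$ be the infimum of $J_\mu$ over the nontrivial real solutions of \eqref{eq:Q}. The convexity criterion of \cite{GSS87,Sha83} turns out to be valid without any spectral assumption or any branch of solutions.

\begin{corollary}\label{cor:action}
Assume that $N\ge2$, $f$ satisfies $(f1)$ and $(f2)$, and $f(t)=o(t^{\frac{N+2}{N-2}})$ as $t\to\infty$ if $N\ge3$. Let $\Lambda\subset(0,\sup_{t>0}2F(t)/t^2)$ be an open interval on which $\mu\mapsto A_\mu$ is strictly convex. Then, for all but countably many $\mu\in\Lambda$, every least action solution of \eqref{eq:Q} is orbitally stable.
\end{corollary}

Convexity alone would not suffice. By \cite[Theorem 1.6]{JL22}, the unstable solutions of Theorem \ref{thm:unstable} are least action solutions and $A_\mu$ is affine on $\Lambda_j$.

To prove Theorem \ref{thm:stable} we do not show that minimizers are isolated, but only that they contain no continuum. For $a,\mu>0$, let $u(r;a,\mu)$ solve
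\begin{equation}\label{eq:ODE}
u''+\frac{N-1}{r}u'+f(u)-\mu u=0,\qquad u(0)=a,\quad u'(0)=0 .
\end{equation}
Let $\Omega$ be the set of pairs $(a,\mu)$ for which $u>0$ and $u'<0$ on $(0,\infty)$ and $u(\infty)=0$. For such a pair let $M(a,\mu)$ be the mass of $u(|\cdot|;a,\mu)$. The solutions of radial Morse index at most one belong to
\[
\Omega_1:=\{(a,\mu)\in\Omega~|~\partial_au(\cdot\,;a,\mu)\text{ has at most one zero in }(0,\infty)\}.
\]
The key point is the following statement, which involves no growth condition.

\begin{proposition}\label{prop:key}
Assume that $N\ge1$ and $f$ satisfies $(f1)$. Then there exists an at most countable set $\mathcal E$ such that $\{(a,\mu)\in\Omega_1~|~M(a,\mu)=m\}$ is totally disconnected for every $m\notin\mathcal E$.
\end{proposition}

This is elementary when $N=1$. When $N\ge2$, it relies on the observation that the shooting problem is real analytic in $\mu$ for fixed $a$, although $f$ is merely $C^1$. To see this we take $u$ as the independent variable, a classical device in uniqueness theory \cite{PS83}. If the proposition failed, $\Omega$ would contain an open set meeting $\Omega_1$. We continue this two-parameter family in $\mu$ until it degenerates, and find two incompatible rates for the degeneration.

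For Theorem \ref{thm:unstable} we solve an inverse problem: we perturb the mass critical power so that the action becomes a prescribed function of the frequency. As in the recovery of a potential from its period function \cite[\S12]{LL76}, an Abel equation appears, and we use the Nash--Moser theorem. The instability is a slow drift along the arc. Its mechanism is the one found by Comech and Pelinovsky \cite{CP03} at a degenerate point of a branch.

Proposition \ref{prop:key} is proved in Section \ref{sect:height}, and Theorem \ref{thm:stable} and Corollary \ref{cor:action} in Section \ref{sect:stab}. Section \ref{sect:NM} treats the inverse problem, and Section \ref{sect:unst} completes the proof of Theorem \ref{thm:unstable}.

\medskip
{\bf Notations.} We write $\|\cdot\|_q$ for the norm of $L^q(\R^N)$ and $\langle\cdot,\cdot\rangle$ for the real $L^2$ pairing. Radial functions are identified with functions of $r=|x|$. We set
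\[
g_\mu(t):=f(t)-\mu t\qquad\text{and}\qquad G_\mu(t):=F(t)-\tfrac12\mu t^2 .
\]
The positive constants $c$ and $C$ may change from line to line.

\section{Solutions with a prescribed maximum}\label{sect:height}

In this section $f$ satisfies $(f1)$, and $N\ge2$ in the three lemmas. Recall that the solution of \eqref{eq:ODE} is a $C^1$ function of $(a,\mu)$, and note that $g_\mu(a)>0$ on $\Omega$.

\begin{lemma}\label{lem:analytic}
Each point of $\Omega$ lies in an open rectangle $U\times\Lambda$ on which there are two real functions $\Phi$ and $\widetilde M$ such that
\begin{itemize}
\item[$(i)$] $\Phi$ is continuous, and $\Phi(a,\cdot)$ and $\widetilde M(a,\cdot)$ are real analytic on $\Lambda$ for each $a\in U$;
\item[$(ii)$] $\Omega\cap(U\times\Lambda)=\{\Phi=0\}$, and $M=\widetilde M$ on this set.
\end{itemize}
Moreover, if $(a,\mu)\in\Omega$ then $u$, $u'$ and $u''$ decay exponentially.
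\end{lemma}
\proof Fix $(a_0,\mu_0)\in\Omega$ and set $h(t):=f(t)/t$. Let $\delta>0$ be small in terms of $N$ and $\mu_0$. Choose $\tau\in(0,a_0)$ so small that $|h|\le\delta^2$ on $(0,\tau]$ and that $u(\cdot\,;a_0,\mu_0)$ takes the value $\tau$ at a radius larger than $\delta^{-2}$.

\smallskip
{\it Step 1: the tail.} Let $|\sqrt\mu-\sqrt{\mu_0}|<\delta$ and $R>\delta^{-2}$. Suppose that $u$ solves the differential equation in \eqref{eq:ODE} on $[R,\infty)$, with $u(R)=\tau$, $u>0$ and $u'<0$. Then $w:=-u'/u>0$ satisfies
\[
w'=w^2-\mu+h(u)-\frac{N-1}{r}w .
\]
If $w>\sqrt\mu+\delta$ at some point, then $w'\ge c\delta w^2$ from there on and $w$ blows up. If $w<\sqrt\mu-\delta$ at some point, then $w'\le-c\delta$ from there on and $w$ vanishes. Hence $\omega:=w-\sqrt\mu$ satisfies $|\omega|\le\delta$. This gives the exponential decay.

In the variable $s:=\log(\tau/u)\in[0,\infty)$ we have
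\[
\frac{dr}{ds}=\frac1{\sqrt\mu+\omega},\qquad \frac{d\omega}{ds}=2\omega-\frac{\omega^2-h(\tau e^{-s})}{\sqrt\mu+\omega}-\frac{N-1}{r}.
\]
For bounded $\omega$ and $r(0)=R$, this system is equivalent to
\begin{equation}\label{eq:tail}
\omega(s)=\int_s^\infty e^{2(s-\sigma)}\Big[\frac{\omega(\sigma)^2-h(\tau e^{-\sigma})}{\sqrt\mu+\omega(\sigma)}+\frac{N-1}{r(\sigma)}\Big]d\sigma,\qquad r(s)=R+\int_0^s\frac{d\sigma}{\sqrt\mu+\omega(\sigma)}.
\end{equation}
Now let $\mu$ and $R$ be complex, with $|\sqrt\mu-\sqrt{\mu_0}|<\delta$ and $\operatorname{Re}R>\delta^{-2}$. For $\omega$ in the closed ball of radius $\delta$ of $C_b([0,\infty),\C)$ we have $|r(s)|\ge\delta^{-2}+cs$. So the right-hand side of the first equation is bounded by $C\delta^2$, and its Lipschitz constant in $\omega$ is at most
\[
C\delta+C\sup_{s\ge0}\frac{s}{(\delta^{-2}+cs)^2}\le C\delta .
\]
Thus \eqref{eq:tail} has a unique solution in this ball. It is real for real data, and it is holomorphic in $(R,\mu)$ as a uniform limit of holomorphic iterates. Consequently
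\[
\Theta(R,\mu):=\sqrt\mu+\omega(0)\qquad\text{and}\qquad T(R,\mu):=\int_0^\infty\frac{\tau^2e^{-2s}r(s)^{N-1}}{\sqrt\mu+\omega(s)}\,ds
\]
are holomorphic. For real data we conclude that a solution with $u(R)=\tau$ has $u>0$ and $u'<0$ on $[R,\infty)$ if and only if $u'(R)=-\tau\Theta(R,\mu)$. In that case $u(\infty)=0$ and $\int_R^\infty u^2r^{N-1}dr=T(R,\mu)$.

\smallskip
{\it Step 2: the core.} Take a small rectangle $U\times\Lambda$ around $(a_0,\mu_0)$. For $(a,\mu)$ in it, the solution of \eqref{eq:ODE} first reaches $\tau$ at a radius $R=R(a,\mu)>\delta^{-2}$, which depends continuously on $(a,\mu)$, and $p:=-u'/r$ is continuous and positive on $[0,R]$. Define
\[
\Phi:=u'(R)+\tau\Theta(R,\mu),\qquad \widetilde M:=|\mathbb S^{N-1}|\Big(\int_0^Ru^2r^{N-1}dr+T(R,\mu)\Big).
\]
By Step 1, only the analyticity in $\mu$ remains to be proved.

Fix $a\in U$ and $\mu_1\in\Lambda$, and regard $y:=r^2$ and $p$ as functions of $\sigma:=a-u\in[0,a-\tau]$. Integrating by parts in $r^Np=\int_0^rg_\mu(u)\rho^{N-1}d\rho$, we find
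\begin{equation}\label{eq:core}
p(\sigma)=\frac{g_\mu(a-\sigma)}N+\frac1N\int_0^\sigma\Big(\frac{y(s)}{y(\sigma)}\Big)^{N/2}g_\mu'(a-s)\,ds,\qquad y(\sigma)=\int_0^\sigma\frac{2\,ds}{p(s)} .
\end{equation}
Let $p_0:=g_{\mu_1}(a)/N>0$, and consider the ball $\|p-p_0\|_\infty\le p_0/10$ of $C([0,\sigma_0],\C)$. On this ball $y(\sigma)/\sigma$ stays in a compact subset of the open right half-plane and is Lipschitz in $p$, uniformly in $\sigma$. Hence, if $\sigma_0$ is small and $\mu\in\C$ is close to $\mu_1$, \eqref{eq:core} defines a contraction of the ball with constant $C\sigma_0$. Its fixed point is holomorphic in $\mu$. For real $\mu$ the true function $p$ lies in the ball, by \eqref{eq:core} and $y(s)\le y(\sigma)$, and so it is the fixed point.

On $[\sigma_0,a-\tau]$ we have the regular system
\[
\frac{dy}{d\sigma}=\frac2p,\qquad \frac{dp}{d\sigma}=\frac{g_\mu(a-\sigma)-Np}{py},
\]
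whose right-hand side is continuous in $\sigma$ and holomorphic in $(y,p,\mu)$. Therefore $p$ and $y/\sigma$, as elements of $C([0,a-\tau])$, are analytic in $\mu$ near $\mu_1$. The same follows for $R=y(a-\tau)^{1/2}$, for $u'(R)=-Rp(a-\tau)$, and for
\[
\int_0^Ru^2r^{N-1}dr=\frac{\tau^2R^N}N+\frac2N\int_0^{a-\tau}(a-\sigma)y(\sigma)^{N/2}d\sigma .
\]
The lemma is proved. \qed

\begin{lemma}\label{lem:end}
Let $\mu_0<\mu_+$ and $\{a\}\times[\mu_0,\mu_+)\subset\Omega$. Then $\mu_+<\infty$ and the following statements hold.
\begin{itemize}
\item[$(i)$] If $(a,\mu_+)\notin\Omega$, then $u_+:=u(\cdot\,;a,\mu_+)$ is nonincreasing on $[0,\infty)$ and $u_+(\infty)>0$.
\item[$(ii)$] $M(a,\cdot)$ is not constant on $[\mu_0,\mu_+)$.
\end{itemize}
\end{lemma}
\proof Since $g_\mu(a)>0$ on $\Omega$, we have $\mu_+\le f(a)/a$.

$(i)$ By continuous dependence, $u_+$ is global, nonnegative and nonincreasing. Suppose that $u_+(\infty)=0$. If $u_+'(r)=0$ for some $r>0$, then $u_+''(r)=0$ because $u_+'\le0$. Thus $g_{\mu_+}(u_+(r))=0$ and $u_+$ is constant, which is absurd. Hence $u_+'<0$ and $(a,\mu_+)\in\Omega$, a contradiction.

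$(ii)$ Suppose that $M(a,\cdot)\equiv m$, and enlarge $\mu_+$ as much as possible while keeping $\{a\}\times[\mu_0,\mu_+)\subset\Omega\cap\{M=m\}$. Then $u_+\in L^2(\R^N)$ by Fatou's lemma, so $(a,\mu_+)\in\Omega$ by Item $(i)$. Apply Lemma \ref{lem:analytic} at this point. The analytic functions $\Phi(a,\cdot)$ and $\widetilde M(a,\cdot)-m$ vanish to the left of $\mu_+$, hence also to the right. This contradicts the maximality of $\mu_+$. \qed

The next lemma excludes two-parameter families of solutions.

\begin{lemma}\label{lem:interior}
No interior point of $\Omega$ belongs to $\Omega_1$.
\end{lemma}
\proof Assume that $(a,\mu_0)\in\Omega_1\cap\operatorname{int}\Omega$, and let $\mu_+$ be maximal with $\{a\}\times[\mu_0,\mu_+)\subset\operatorname{int}\Omega$. Then $(a,\mu_+)\notin\Omega$. Indeed, otherwise take the rectangle $U\times\Lambda$ of Lemma \ref{lem:analytic} at this point. For all $a'$ near $a$ the function $\Phi(a',\cdot)$ vanishes on an interval, hence on $\Lambda$, so that $(a,\mu_+)\in\operatorname{int}\Omega$, against the maximality. Lemma \ref{lem:end} now gives $b:=u_+(\infty)>0$.

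For $\mu\in[\mu_0,\mu_+)$ we write
\[
u_\mu:=u(\cdot\,;a,\mu),\qquad \vartheta_\mu:=\partial_au(\cdot\,;a,\mu),\qquad\phi_\mu:=\partial_\mu u(\cdot\,;a,\mu),
\]
and we often drop the index. With $L:=-\Delta-g_\mu'(u)$ we have
\begin{equation}\label{eq:lin}
L\vartheta=0,\qquad L\phi=-u,\qquad Lu'=-\frac{N-1}{r^2}u',\qquad \vartheta(0)=1,\qquad\phi(0)=0 .
\end{equation}
The constants below are independent of $\mu$.

\smallskip
{\it Step 1: $\vartheta_\mu$ has at most one zero.} Given $\mu_1\in[\mu_0,\mu_+)$, choose $r_1$ with $\vartheta_{\mu_1}(r_1)\ne0$, so large that $g_\mu'<0$ on $[0,u(r_1;a',\mu)]$ for all $(a',\mu)$ near $(a,\mu_1)$. These pairs lie in $\Omega$. If $a'\neq a$, the functions $u(\cdot\,;a',\mu)$ and $u_\mu$ cannot meet in $[r_1,\infty)$, since by the maximum principle they would coincide beyond the meeting point. The zeros of $\vartheta_\mu$ are simple, so a zero in $(r_1,\infty)$ would produce such a meeting point for $a'$ close to $a$. Thus, for $\mu$ near $\mu_1$, all zeros lie in $(0,r_1)$, and their number is locally constant. It is at most one for $\mu=\mu_0$, hence for all $\mu$.

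We denote the zero by $\rho_\mu$, and put $\rho_\mu:=\infty$ if there is none.

\smallskip
{\it Step 2: energy estimates.} Set
\[
\mathcal H_\mu(r):=\frac12u'(r)^2+G_\mu(u(r))=(N-1)\int_r^\infty\frac{u'(s)^2}{s}\,ds>0 .
\]
Since $\mathcal H_\mu\le G_\mu(a)$, we have $|u'|\le C$. Therefore
\begin{equation}\label{eq:upper}
\int_0^\infty u'^2dr\le C\int_0^\infty|u'|\,dr=Ca,\qquad \mathcal H_\mu(r)\le\frac Cr .
\end{equation}
Fix $\tau\in(0,b)$ such that $G_{\mu_0}(t)\le-\mu_0t^2/4$ on $[0,\tau]$, and define $R_\mu$ by $u_\mu(R_\mu)=\tau$. Then $R_\mu$ is continuous in $\mu$ and $R_\mu\to\infty$ as $\mu\to\mu_+$. From now on $\mu$ is close to $\mu_+$. On $[R_\mu,\infty)$ the positivity of $\mathcal H_\mu$ gives $-u'\ge cu$. Hence $u(R_\mu)-u(R_\mu+1)\ge c$, and so
\begin{equation}\label{eq:lower}
\int_{R_\mu}^{R_\mu+1}u'^2dr\ge c,\qquad \mathcal H_\mu(r)\ge\frac c{R_\mu}\quad\text{for } r\le R_\mu .
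\end{equation}

The bounds \eqref{eq:upper} pass to $u_+$ and to $\mathcal H_+:=\frac12u_+'^2+G_{\mu_+}(u_+)\ge0$. It follows that
\[
\mathcal H_+(r)=(N-1)\int_r^\infty\frac{u_+'(s)^2}{s}\,ds=o(1/r)\qquad\text{as } r\to\infty .
\]
If $t\in(0,b)$, then $t=u_\mu(r_\mu)$ with $r_\mu\to\infty$, and $G_\mu(t)\le C/r_\mu$. Thus $G_{\mu_+}\le0$ on $[0,b]$. If $t\in(b,u_+(r)]$, then $t=u_+(r')$ for some $r'\ge r$, and $G_{\mu_+}(t)\le\mathcal H_+(r')\le\mathcal H_+(r)$. In conclusion,
\begin{equation}\label{eq:Gplus}
\max_{0\le t\le u_+(r)}G_{\mu_+}(t)=o(1/r)\qquad\text{as } r\to\infty .
\end{equation}

\smallskip
{\it Step 3: there is $\kappa\in(0,\frac12)$ such that $\rho_\mu>\kappa R_\mu$.} We may suppose that $\rho:=\rho_\mu\le R_\mu/16$. As $\vartheta$ does not vanish on $(\rho,\infty)$, the quadratic form of $L$ is nonnegative on $H^1_0(\{|x|>\rho\})$. As in \cite{CC04}, we test it with a multiple $\xi u'$ of $u'$, taking $\xi:=(r^{3/4}-\rho^{3/4})^+$. By \eqref{eq:lin},
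\[
\int_\rho^\infty u'^2\Big(\xi'^2-\frac{N-1}{r^2}\xi^2\Big)r^{N-1}dr\ge0 .
\]
Here $\xi'^2=\frac9{16}r^{-1/2}$, while $\xi^2/r^2\ge\frac{49}{64}r^{-1/2}$ for $r\ge16\rho$. Using \eqref{eq:lower} and \eqref{eq:upper}, we get
\[
cR_\mu^{N-\frac32}\le\frac{13}{64}\int_{16\rho}^\infty u'^2r^{N-\frac32}dr\le\frac9{16}\int_\rho^{16\rho}u'^2r^{N-\frac32}dr\le C\rho^{N-\frac32}.
\]
Since $N\ge2$, this proves the assertion.

\smallskip
{\it Step 4: for $0<r<\rho_\mu$ one has}
\begin{equation}\label{eq:growth}
\phi(r)>0\qquad\text{and}\qquad X(r):=\int_0^ru\phi\,s^{N-1}ds\ge c\,u(r)^2r^{N+2}.
\end{equation}
On $(0,\rho_\mu)$ put $z(r):=\int_0^ru\vartheta s^{N-1}ds>0$ and $y:=\phi/\vartheta$. By \eqref{eq:lin}, $r^{N-1}\vartheta^2y'=z$. So $y$ is positive and increasing, $\phi>0$, and $X=\int_0^rz'y\,ds\le zy$. The function $Y:=1/(zy)$ therefore satisfies
\[
XY\le1,\qquad -Y'\ge\frac{y'}{zy^2}=\frac1{r^{N-1}\phi^2},\qquad X'^2(-Y')\ge u^2r^{N-1}.
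\]
An integration by parts gives $\int_0^r(-Y')X^{4/3}ds\le\frac43\int_0^rYX^{1/3}X'ds\le4X(r)^{1/3}$. By H\"older's inequality,
\[
\int_0^r(u^2s^{N-1})^{\frac13}ds\le\Big(\int_0^rX'X^{-\frac23}ds\Big)^{\frac23}\Big(\int_0^r(-Y')X^{\frac43}ds\Big)^{\frac13}\le\big(36X(r)\big)^{\frac13}.
\]
As $u$ is decreasing, \eqref{eq:growth} follows.

\smallskip
{\it Conclusion.} Let $\mu_n$ minimize $R_\mu$ on $[\mu_+-\frac1n,\mu_+)$. Set
\[
R_n:=R_{\mu_n}\to\infty,\qquad r_n:=\kappa R_n,\qquad\eps_n:=\mu_+-\mu_n .
\]
For all $\mu\in[\mu_n,\mu_+)$ we have $r_n<\rho_\mu$ and $u_\mu(r_n)\ge\tau$. We can thus integrate both inequalities of \eqref{eq:growth} at $r=r_n$ over $\mu\in[\mu_n,\mu_+)$. This gives
\[
u_{\mu_n}(r_n)\le u_+(r_n)\qquad\text{and}\qquad c\,\eps_nr_n^{N+2}\le\int_0^{r_n}u_+^2s^{N-1}ds\le a^2r_n^N .
\]
In particular $\eps_n\le CR_n^{-2}$. Choose $s_n\in(r_n,R_n)$ with $|u_{\mu_n}'(s_n)|\le2a/R_n$. Since $u_{\mu_n}(s_n)\le u_+(r_n)$, we deduce from \eqref{eq:lower} and \eqref{eq:Gplus} that
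\[
\frac c{R_n}\le\mathcal H_{\mu_n}(s_n)\le\frac{2a^2}{R_n^2}+G_{\mu_+}(u_{\mu_n}(s_n))+\frac12\eps_na^2=o\Big(\frac1{R_n}\Big).
\]
This contradiction proves the lemma. \qed

\noindent{\bf Proof of Proposition \ref{prop:key}.} Let $N=1$. The conservation of $\frac12u'^2+G_\mu(u)$ shows that $\mu=2F(a)/a^2$ on $\Omega$. Let $\mathcal E$ be the set of the values $M(a,\mu)$ with $(a,\mu)\in\Omega$ and $a$ rational. For $m\notin\mathcal E$, the coordinate $a$ takes no rational value on $\Omega\cap\{M=m\}$. It is therefore constant on each connected subset, and so is $\mu$.

Let $N\ge2$. Cover $\Omega$ by countably many rectangles $U_k\times\Lambda_k$ from Lemma \ref{lem:analytic}, with functions $\Phi_k$. The set $B_k:=\{a\in U_k~|~\Phi_k(a,\cdot)\equiv0\}$ is closed in $U_k$, so $B_k\setminus\operatorname{int}B_k$ is nowhere dense. By Baire's theorem there is a countable dense set $D\subset(0,\infty)$ that avoids all the sets $B_k\setminus\operatorname{int}B_k$.

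Let $a\in D\cap U_k$. If $a\notin B_k$, then $\Omega\cap(\{a\}\times\Lambda_k)$ is at most countable by analyticity. If $a\in\operatorname{int}B_k$, then $\{a\}\times\Lambda_k\subset\operatorname{int}\Omega$, and this segment does not meet $\Omega_1$ by Lemma \ref{lem:interior}. Hence
\[
\mathcal E:=\{M(a,\mu)~|~(a,\mu)\in\Omega_1,\ a\in D\}
\]
is at most countable. For $m\notin\mathcal E$, a connected subset of $\Omega_1\cap\{M=m\}$ projects onto an interval of the $a$-axis that misses $D$. So it is a segment on which $a$ is constant, and by Lemma \ref{lem:end} $(ii)$ it is a point. \qed

\section{Orbital stability}\label{sect:stab}

In this section $f$ satisfies $(f1)$ and $(f2)$. We use the following standard facts.

The functional $I$ is $C^1$ on $H^1$. If $\mu>0$, then $J_\mu(w)\ge c\|w\|_{H^1}^2$ for small $w$. If $u_n\to u$ weakly in $H^1$ and almost everywhere, then $J_\mu(u_n)=J_\mu(u)+J_\mu(u_n-u)+o(1)$, see \cite{BrL83}. The map $u\mapsto|u|$ is continuous on $H^1$ and $I(|u|)\le I(u)$.

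Real solutions of \eqref{eq:Q} are of class $C^2$, vanish at infinity, and satisfy the Pohozaev identity \cite{BL83}
\begin{equation}\label{eq:Poh}
P_\mu(v):=J_\mu(v)-\tfrac1N\|\nabla v\|_2^2=0 .
\end{equation}
A sequence of real solutions that converges in $H^1$, with convergent frequencies, converges locally uniformly. In the case of critical growth this holds because the estimate of \cite{BK79} is uniform on compact subsets of $H^1$. Finally, if $\mu>0$, a nontrivial nonnegative solution is positive, and it is radial about some point with $v'<0$ for $r>0$; see \cite{LN93} for $N\ge2$ and \cite[Lemma 3.1]{JL22} for $N=1$.

Let $\mathcal R$ denote the set of the functions $u(|\cdot|;a,\mu)$ with $(a,\mu)\in\Omega_1$.

\begin{lemma}\label{lem:index}
Let $u\in S_m$. Assume that $v:=|u|$ is a local minimizer of $I_{|S_m}$ with $\mu:=\mu(v)>0$, and that $I(u)=I(v)$. Then $u\in\mathcal R$ up to a constant phase and a translation.
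\end{lemma}
\proof After a translation, $v=u(|\cdot|;a,\mu)$ with $(a,\mu)\in\Omega$. Since $v$ is continuous and positive and $|\nabla u|^2=|\nabla v|^2+v^2|\nabla(u/v)|^2$, the equality $I(u)=I(v)$ shows that $u/v$ is constant.

Let $L:=-\Delta-g_\mu'(v)$, and let $\mathcal V$ be the space of real, radial, compactly supported Lipschitz functions orthogonal to $v$. For $\varphi\in\mathcal V$, the functional $J_\mu$ is $C^2$ on the span of $v$ and $\varphi$. Expanding it along $\sqrt m\,(v+s\varphi)/\|v+s\varphi\|_2$ gives $\langle L\varphi,\varphi\rangle\ge0$.

Suppose that $\vartheta:=\partial_au(\cdot\,;a,\mu)$ has two zeros $r_1<r_2$. Some nonzero combination $\varphi$ of $\vartheta\mathbf 1_{[0,r_1]}$ and $\vartheta\mathbf 1_{[r_1,r_2]}$ lies in $\mathcal V$, and $\langle L\varphi,\varphi\rangle=0$. Thus $\varphi$ minimizes the quadratic form on $\mathcal V$, and $L\varphi=\gamma v$ for some $\gamma\in\R$. As $\varphi=0$ for $r>r_2$, we get $\gamma=0$ and then $\varphi\equiv0$, a contradiction. Hence $(a,\mu)\in\Omega_1$. \qed

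\begin{lemma}\label{lem:compact}
Let $v$ be a positive local minimizer of $I_{|S_m}$ with $\mu:=\mu(v)>0$. Then there exists $\delta>0$ such that any sequence with
\[
\|u_n-v\|_{H^1}\le\delta,\qquad\|u_n\|_2^2\to m,\qquad I(u_n)\to I(v)
\]
has a subsequence converging in $H^1$. The limit belongs to $\mathcal R$ up to a phase and a translation.
\end{lemma}
\proof Along a subsequence, $u_n\to u$ weakly and almost everywhere, and $\|u_n-u\|_{H^1}^2\to\ell\le4\delta^2$. For small $\delta$ the splitting of $J_\mu$ gives
\[
J_\mu(v)\ge J_\mu(u)+c\,\ell .
\]
Since $0\le m-\|u\|_2^2\le\ell$, the function $\tilde u:=\sqrt m\,u/\|u\|_2\in S_m$ satisfies $\|\tilde u-u\|_{H^1}\le C\ell$. The constants $c$ and $C$ do not depend on $\delta$. As $J_\mu'$ is continuous and $J_\mu'(v)=0$, for small $\delta$ we have
\[
J_\mu(v)\le J_\mu(\tilde u)\le J_\mu(u)+\tfrac12c\,\ell .
\]
Hence $\ell=0$, $u\in S_m$ and $I(u)=I(v)$.

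If $\delta$ is small, $|u|$ lies in an open neighborhood of $v$ in $S_m$ on which $I\ge I(v)$. Thus $|u|$ is a local minimizer with $I(|u|)=I(u)$. Its frequency $-I'(|u|)|u|/m$ is close to $\mu$, so it is positive and Lemma \ref{lem:index} applies. \qed

\noindent{\bf Proof of Theorem \ref{thm:stable}.} Let $\mathcal E$ be given by Proposition \ref{prop:key} and let $m\notin\mathcal E$.

We first prove Item $(ii)$. By Lemma \ref{lem:index} we may assume that $v\in\mathcal R$. With $\delta$ as in Lemma \ref{lem:compact}, set
\[
\mathcal K:=\{u\in\mathcal R\cap S_m~|~I(u)=I(v),\ d(u,v)\le\delta/2\}.
\]
By that lemma, any sequence in $\mathcal K$ has a subsequence which converges to an element of $\mathcal K$ after changes of phase and translations. The translations are bounded, because $u(x)\le C|x|^{-N/2}$ for $u\in\mathcal K$. Since all these functions are positive and radially decreasing, the subsequence itself converges to the same limit. So $\mathcal K$ is compact in $H^1$.

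The map $u\mapsto(u(0),\mu(u))$ is continuous and injective from $\mathcal K$ into $\Omega_1\cap\{M=m\}$. Hence $\mathcal K$ is totally disconnected. In a totally disconnected compact metric space, each point has arbitrarily small neighborhoods that are both open and closed. Given $\eps\in(0,\delta/2)$, we can thus split $\mathcal K$ into two disjoint compact sets $\mathcal K_1\ni v$ and $\mathcal K_2$, with $\|u-v\|_{H^1}<\eps/2$ on $\mathcal K_1$. Distinct elements of $\mathcal K$ are at positive distance for $d$. So there is $\eta\in(0,\eps/2)$ with $d(u,\mathcal K_1)>\eta$ for all $u\in\mathcal K_2$.

Suppose that the property in Definition \ref{def:stab} fails for this $\eps$. Then there are solutions $\psi_n$ with $\psi_n(0)\to v$ and, by continuity, times $t_n$ with $d(\psi_n(t_n),\mathcal K_1)=\eta$. In particular $d(\psi_n(t_n),v)<\eps$. By the conservation laws and Lemma \ref{lem:compact}, $d(\psi_n(t_n),u)\to0$ along a subsequence for some $u\in\mathcal K$. Then $d(u,\mathcal K_1)=\eta$, which is impossible both for $u\in\mathcal K_1$ and for $u\in\mathcal K_2$.

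To prove Item $(i)$, let $v$ be an energy ground state. Then so is $|v|$. Mass preserving dilations of a bounded function show that $E_m\le0$, and \eqref{eq:Poh} gives
\[
\tfrac12\mu(|v|)\,m=\tfrac1N\|\nabla|v|\|_2^2-E_m>0 .
\]
By Lemma \ref{lem:index}, $v$ is positive up to a phase, and Item $(ii)$ applies. \qed

\noindent{\bf Proof of Corollary \ref{cor:action}.} Under the present assumptions, for $\nu\in\Lambda$ the number $A_\nu$ is the infimum of $J_\nu$ over the real functions $u\ne0$ with $P_\nu(u)=0$, see \cite{JT03}. Let $v$ be a least action solution with frequency $\mu\in\Lambda$ and mass $m$. Since $P_\mu'(v)v=-\frac2N\|\nabla v\|_2^2\neq0$, there is a $C^1$ function $t(\nu)$ with $t(\mu)=1$ and $P_\nu(t(\nu)v)=0$. Hence
\[
A_\nu\le J_\nu(t(\nu)v)=A_\mu+\tfrac12(\nu-\mu)m+o(|\nu-\mu|).
\]
Being convex, $A$ is differentiable at $\mu$ with derivative $m/2$. By strict convexity, the case $m\in\mathcal E$ occurs for at most countably many $\mu$.

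If $u\in S_m$ is close to $|v|$, the equation $P_\nu(|u|)=0$ defines a number $\nu$ close to $\mu$, and
\[
I(u)\ge J_\nu(|u|)-\tfrac12\nu m\ge A_\nu-\tfrac12\nu m\ge A_\mu-\tfrac12\mu m=I(|v|).
\]
So $|v|$ is a local minimizer, with frequency $\mu$. Lemma \ref{lem:index} and Theorem \ref{thm:stable} $(ii)$ complete the proof. \qed

\section{Prescribing the action}\label{sect:NM}

Let $p:=1+4/N$. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=c_0Q^p$, where $c_0>0$ is chosen so that $Q(0)=1$. Recall from \cite{K89,W85} that $Q$ is unique and that $-\Delta+1-pc_0Q^{p-1}$ is invertible on radial $L^2$ functions. Also, $Q$ is comparable to $(1+r)^{\frac{1-N}2}e^{-r}$. With $m_c:=\|Q\|_2^2$, the sharp Gagliardo--Nirenberg inequality \cite{W83} reads
\begin{equation}\label{eq:GN}
\frac{c_0}{p+1}\|u\|_{p+1}^{p+1}\le\frac12\Big(\frac{\|u\|_2^2}{m_c}\Big)^{2/N}\|\nabla u\|_2^2 .
\end{equation}
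For $f(t)=c_0t^p$, the positive radial solution of frequency $\mu$ is $Q_\mu:=\mu^{N/4}Q(\sqrt\mu\,\cdot)$. It has mass $m_c$ and energy zero. We set $\nu_k:=k^{4/N}$, so that $Q_{\nu_k}(0)=k$, and we introduce
\begin{align*}
\mathcal F&:=\{K\in C^\infty(\R)~|~\operatorname{supp}K\subset[1,6]\},\qquad\mathcal U:=\{K\in\mathcal F~|~\|K\|_{C^3}<\delta\},\\
\mathcal G&:=\{e\in C^\infty([1,\nu_4])~|~e\text{ vanishes to infinite order at }1\}.
\end{align*}
For $K\in\mathcal U$ and $t\ge0$ let $F_K(t):=\frac{c_0}{p+1}t^{p+1}+K(t)$, and let $J_{K,\mu}$ be the corresponding action.

\begin{lemma}\label{lem:branch}
There exist $\delta,\delta'>0$ such that, for $K\in\mathcal U$ and $\mu\in[\nu_{1/2},\nu_7]$, the functional $J_{K,\mu}$ has a positive radial critical point $v=v_{K,\mu}$ with the following properties.
\begin{itemize}
\item[$(i)$] $v$ is the only positive radial critical point with $\|v-Q_\mu\|_\infty\le\delta'$, and $-\Delta+\mu-F_K''(v)$ is invertible on radial functions. In particular $v=Q_\mu$ if $K=0$ on $[0,\mu^{N/4}]$.
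\item[$(ii)$] The map $\mu\mapsto v$ is $C^1$ into $H^1$ and $C^2$ into $L^2$. Moreover $\frac12Q_\mu\le v\le\frac32Q_\mu$, and $|\partial_\mu^jv|\le C(1+r)^jv$ for $j=1,2$.
\item[$(iii)$] The function $a_K(\mu):=v(0)$ satisfies $a_K'\ge c$, $a_K(1)=1$, $a_K(\nu_4)<5$ and $a_K(\nu_7)>6$.
\item[$(iv)$] There is $r_0$, independent of $K$ and $\mu$, such that $v<1$ for $r\ge r_0$ and $v'/r\le-c$ for $r\le r_0$.
\end{itemize}
\end{lemma}
\proof Let $X_q$ be the Banach space of continuous radial functions with norm $\|z/Q^q\|_\infty$. For $q>1$, the variation of constants formula shows that $w=(1-\Delta)^{-1}z$ satisfies
\begin{equation}\label{eq:res}
|w|+|w'|+|w'|/r+|w''|\le C\|z\|_{X_q}Q .
\end{equation}
Moreover $(1-\Delta)^{-1}:X_p\to X_1$ is compact. Indeed, the part of $z$ outside a large ball is small in $X_q$ for $1<q<p$, and the remaining part is handled by Ascoli's theorem.

Write $\lambda:=\mu^{N/4}$ and $v=\lambda w(\sqrt\mu\,\cdot)$. The equation becomes
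\begin{equation}\label{eq:w}
w-(1-\Delta)^{-1}\big[c_0w^p+\lambda^{-p}K'(\lambda w)\big]=0 .
\end{equation}
On $\{\|w-Q\|_{X_1}<\frac12\}$ the bracket is a smooth function of $(w,\mu)$ with values in $X_p$; note that $K'(\lambda w)$ is supported in a fixed ball. For $K=0$, the linearization at $Q$ is an injective compact perturbation of the identity, hence invertible. The implicit function theorem gives a solution $w\in X_1$, smooth in $\mu$, with $\|w-Q\|_{X_1}+\|\partial_\mu w\|_{X_1}\le C\delta$. Items $(ii)$--$(iv)$ follow from this and \eqref{eq:res}, since $Q'/r$ is continuous and negative on $[0,\infty)$.

If $V$ is radial and uniformly close to $pc_0Q_\mu^{p-1}$, then $-\Delta+\mu-V$ is invertible on radial functions. Applying this to $V=F_K''(v)$, and to the equation for the difference of two solutions, we obtain Item $(i)$. \qed

We now define
\[
\mathcal P(K)(\mu):=J_{K,\mu}(v_{K,\mu})-\tfrac12\mu m_c .
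\]
This function vanishes for $\mu\le1$, so by restriction $\mathcal P$ maps $\mathcal U$ into $\mathcal G$. Since $v_{K,\mu}$ is a critical point and $\mathcal P(0)=0$, we have
\begin{gather}
\frac{d}{d\mu}\mathcal P(K)(\mu)=\frac12\big(\|v_{K,\mu}\|_2^2-m_c\big),\label{eq:mass}\\
\big(D\mathcal P(K)H\big)(\mu)=-\int_{\R^N}H(v_{K,\mu})\,dx,\qquad\mathcal P(K)(\mu)=-\int_0^1\!\int_{\R^N}K(v_{sK,\mu})\,dx\,ds .\label{eq:DP}
\end{gather}

\begin{lemma}\label{lem:open}
The map $\mathcal P:\mathcal U\to\mathcal G$ is open for the $C^\infty$ topologies.
\end{lemma}
\proof We use the Nash--Moser theorem in the following form \cite[Part III, Theorem 1.1.3]{H82}. A smooth tame map between tame Fr\'echet spaces is locally surjective if its derivative has a smooth tame family of right inverses. Here smooth tame means that the map and all its iterated directional derivatives exist and are continuous, and that the $C^n$ norm of each of them is locally bounded by $C_n$ times one plus the $C^{n+k}$ norms of its arguments, with $k$ independent of $n$.

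On a compact interval, the space $C^\infty$ and its subspace $C_0^\infty$ of functions that are flat at both ends are tame \cite[Part II, \S1.3]{H82}. Thus $\mathcal F$ is tame. So is $\mathcal G$, as a tame direct summand of $C_0^\infty\times C^\infty$. Indeed, if $\zeta_1$ is a cut-off equal to $1$ near $1$ and to $0$ near $\nu_4$, then $e\mapsto(\zeta_1e,e)$ has the left inverse $(e_1,e_2)\mapsto e_1+(1-\zeta_1)e_2$.

\smallskip
{\it Step 1: a criterion for tameness.} Let the data $K\in\mathcal U$ and $e\in\mathcal G$ depend smoothly on a parameter $\varsigma$ in a finite dimensional closed cube. Let $[n]$ denote one plus their $C^n$ norm in all variables. Consider a Banach space valued function $z$ built from the data, depending on $\varsigma$ and on finitely many other variables in a fixed compact convex set. We call $z$ \emph{controlled} if it is smooth and if, for some $k$,
\[
\|z\|_{C^n}\le C_n[n+k]\qquad\text{for all } n,
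\]
where $C_n$ depends on the data only through an upper bound for $[k+1]$.

By interpolation, $[k+1+i]\,[k+1+j]\le C[k+1]\,[k+1+i+j]$. Hence sums, products, derivatives, integrals and compositions of controlled functions are controlled. The same is true of implicit functions. Suppose that $z$ is smooth and bounded and solves $\Gamma(z(x),x)=0$, that $(\partial_z\Gamma)^{-1}$ is bounded, and that $\|D^j\Gamma\|\le C_j[j+k]$ along the solution. Put $\hat z(x):=(z(x),x)$. Then $D\hat z$ is bounded, and for $n\ge2$ the quantity $\partial_z\Gamma\cdot D^nz$ is a sum of terms
\[
D^j\Gamma\,(D^{n_1}\hat z,\dots,D^{n_j}\hat z),\qquad j\ge2,\qquad(j-1)+\sum_i(n_i-1)=n-1 .
\]
Induction and the interpolation inequality show that $z$ is controlled.

A map of $(K,e)$ whose values are controlled is smooth tame. Indeed, the data $(K,e)+\sum_i\varsigma_i(H_i,e_i)$ give the existence of all directional derivatives and their tame bounds. The continuity of each derivative then follows from multilinearity and the bound on the next one.

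\smallskip
{\it Step 2: the branch is controlled.} The derivatives of order $j$ of the left-hand side of \eqref{eq:w} are bounded by $C_j[j+1]$. By Step 1, $w\in X_1$ is a controlled function of $\mu$. So is $a_K$, and so is $\mathcal P(K)$ by \eqref{eq:DP} after rescaling $x$. The inverse $\mu_K(a)$ of $a_K$ is controlled on $[1,6]$.

For $y\in[0,r_0^2]$, the function $W(s):=v_{K,\mu}(s\sqrt y)$ solves in $C([0,1])$ the equation
\[
W(s)=a_K(\mu)-y\int_0^s\sigma^{1-N}\int_0^\sigma\tau^{N-1}\big(F_K'(W)-\mu W\big)(\tau)\,d\tau\,d\sigma .
\]
Its values stay in a fixed compact subset of $(0,\infty)$, and the linearization is the identity plus a Volterra operator with bounded kernel. Hence $U(y,\mu):=W(1)=v_{K,\mu}(\sqrt y)$ is controlled, up to $y=0$. By Lemma \ref{lem:branch} $(iv)$ we have $\partial_yU\le-c$. So the equation $U(Y,\mu_K(a))=t$ defines a controlled function $Y(t,a)$ on the triangle $1\le t\le a\le6$, with $c\le-\partial_tY\le C$. As $Y(a,a)=0$, we can write
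\[
Y(t,a)=(a-t)Y_1(t,a),\qquad Y_1(t,a):=-\int_0^1\partial_tY(t+\theta(a-t),a)\,d\theta\ge c .
\]
Taking $t=v_{K,\mu}(r)$ as the variable of integration in \eqref{eq:DP}, we obtain
\begin{equation}\label{eq:Abel}
-\big(D\mathcal P(K)H\big)(\mu_K(a))=\int_1^a(a-t)^{\frac N2-1}b(t,a)H(t)\,dt=:\mathcal AH(a),
\end{equation}
where $b:=\frac12|\mathbb S^{N-1}|\,Y_1^{N/2-1}|\partial_tY|\ge c$ is controlled.

\smallskip
{\it Step 3: the right inverse.} Extend $e\in\mathcal G$ to $[1,\nu_7]$ by Seeley's operator \cite{Se64}, which is linear and bounded on each $C^n$. Set $h(a):=-e(\mu_K(a))$ on $[1,6]$ and $h:=0$ for $a<1$. To solve $\mathcal AH=h$, we apply the injective operator $\mathcal Th(a):=\int_1^a(a-s)^{N/2-1}h(s)\,ds$. By Fubini's theorem,
\[
\mathcal T\mathcal AH(a)=\int_1^a(a-t)^{N-1}B(t,a)H(t)\,dt,
\]
where
\[
B(t,a):=\int_0^1\big(\theta(1-\theta)\big)^{\frac N2-1}b\big(t,t+\theta(a-t)\big)\,d\theta\ge c .
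\]
The derivatives of order less than $N$ of $\mathcal T\mathcal AH$ and of $\mathcal Th$ vanish at $a=1$. Differentiating $N$ times, we see that $\mathcal AH=h$ is equivalent to
\[
(N-1)!\,B(a,a)H(a)+\int_1^a\partial_a^N\big[(a-t)^{N-1}B(t,a)\big]H(t)\,dt=\int_0^5s^{\frac N2-1}h^{(N)}(a-s)\,ds .
\]
This is a Volterra equation of the second kind, with controlled coefficients and right-hand side. It has a unique continuous solution on $[1,6]$. Applying Step 1 to the unknown $s\mapsto H(1+s(a-1))$ in $C([0,1])$, with parameter $a$, shows that $H$ is controlled. By Gronwall's lemma $H$ is flat at $1$, since the right-hand side is.

Fix a smooth function $\zeta$ with
\begin{equation}\label{eq:zeta}
0\le\zeta\le1,\qquad\zeta=1\ \text{ on }[0,5],\qquad\zeta=0\ \text{ on }[6,\infty).
\end{equation}
Then $V(K)e:=\zeta H$, extended by zero, belongs to $\mathcal F$, is linear in $e$ and is controlled. Since $a_K(\nu_4)<5$, formula \eqref{eq:Abel} gives $D\mathcal P(K)V(K)e=e$ on $[1,\nu_4]$. The Nash--Moser theorem thus applies on every open subset of $\mathcal U$, and the lemma follows. \qed

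\section{Unstable energy ground states}\label{sect:unst}

\noindent{\bf Proof of Theorem \ref{thm:unstable} $(i)$.} Choose $K_*\in\mathcal U$ which is negative on $(3,6)$ and zero elsewhere. By \eqref{eq:DP} and Lemma \ref{lem:branch} $(i)$,
\begin{equation}\label{eq:wall}
\mathcal P(K_*)\ge0,\qquad\mathcal P(K_*)(\mu)=0\quad\text{for }\mu\le\nu_3 .
\end{equation}
Next choose $e\in\mathcal G$, extended by zero for $\mu\le1$, with $e(\nu_2)=-1<e(\mu)$ for $\mu\ne\nu_2$. We also require that, in a neighborhood of $\nu_2$, the function $e''$ is nonnegative and vanishes exactly at $\nu_2$ and on a sequence of disjoint nontrivial compact intervals $\Lambda_j\subset(\nu_2,\nu_3)$ converging to $\nu_2$. This is possible because every closed set is the zero set of a smooth nonnegative function.

The constants $\sigma_j:=e'_{|\Lambda_j}$ are distinct and tend to zero. After discarding finitely many $j$,
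\begin{equation}\label{eq:argmin}
\min_{\mu\in[\nu_{1/2},\nu_4]}\big(e(\mu)-\sigma_j\mu\big)\ \text{ is negative and is achieved exactly on }\Lambda_j .
\end{equation}
By Lemma \ref{lem:open}, for small $\eps>0$ there is $K_\eps\in\mathcal U$ such that
\[
\mathcal P(K_\eps)=\mathcal P(K_*)+\eps e,\qquad K_\eps\to K_*\quad\text{as }\eps\to0 .
\]
With $\zeta$ as in \eqref{eq:zeta}, we define
\[
F:=\zeta F_{K_\eps},\qquad f:=F'\ \text{ on }[0,\infty),\qquad m_j:=m_c+2\eps\sigma_j,\qquad v_\mu:=v_{K_\eps,\mu}.
\]
The odd extension of $f$ has the required regularity and is supported in $[-6,6]$. For $\mu\le\nu_4$ we have $v_\mu<5$, so $v_\mu$ solves \eqref{eq:Q}. Whenever such a $v_\mu$ lies in $S_{m_j}$,
\begin{equation}\label{eq:energy}
I(v_\mu)=\mathcal P(K_*)(\mu)+\eps\big(e(\mu)-\sigma_j\mu\big).
\end{equation}
By \eqref{eq:mass} and \eqref{eq:wall}, $v_\mu\in S_{m_j}$ for all $\mu\in\Lambda_j$. Hence $E_{m_j}<0$, and this infimum is achieved by \cite[Theorem 1.1]{JL22}. As seen in Section \ref{sect:stab}, each minimizer is, up to phase and translation, positive and radially decreasing with positive frequency.

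\smallskip
{\bf Claim.} If $\eps$ is small then, for all $j$, each such minimizer is $v_\mu$ for some $\mu\in[\nu_{1/2},\nu_4]$.

Otherwise there are $\eps_n\to0$ and minimizers $u_n$ for the corresponding functions $F_n$, with frequencies $\mu_n$, which are not of this form. Their masses tend to $m_c$ and their energies are negative. Since $|F_n'(t)|\le C\min\{t,t^p\}$, the sequences $\|u_n\|_{H^1}$ and $\mu_n$ are bounded. We have $u_n(0)<6$, because $F_n'(u_n(0))>0$. We also have $u_n(0)>1$, since otherwise $u_n=Q_{\mu_n}$ would have energy zero.

Along a subsequence, $\mu_n\to\mu$ and $u_n\to u$ weakly in $H^1$ and locally uniformly. As $u_n\le C|x|^{-N/2}$, the convergence is uniform and holds in $L^{p+1}$. Moreover $u(0)\ge1$ and $\|u\|_2^2\le m_c$. The function $F_*:=\zeta F_{K_*}$ satisfies $F_*(t)\le\frac{c_0}{p+1}t^{p+1}$, with strict inequality exactly for $t>3$. By \eqref{eq:GN},
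\[
\frac12\|\nabla u\|_2^2\le\int_{\R^N}F_*(u)\,dx\le\frac{c_0}{p+1}\|u\|_{p+1}^{p+1}\le\frac12\|\nabla u\|_2^2 .
\]
Equality holds throughout. So $u\le3$, and $u$ is a solution of the pure power equation with energy zero. Then $\mu>0$ by \eqref{eq:Poh}, and $u=Q_\mu$ with $1\le\mu\le\nu_3$. For large $n$ we thus have $\mu_n\in[\nu_{1/2},\nu_4]$, $u_n<5$ and $\|u_n-Q_{\mu_n}\|_\infty\le\delta'$. Lemma \ref{lem:branch} $(i)$ gives $u_n=v_{K_{\eps_n},\mu_n}$, a contradiction.

\smallskip
{\bf Conclusion.} Fix such an $\eps$. By the claim, \eqref{eq:wall}, \eqref{eq:argmin} and \eqref{eq:energy}, the energy ground states of mass $m_j$ are exactly the $v_\mu$ with $\mu\in\Lambda_j$, up to phase and translation. \qed

\noindent{\bf Proof of Theorem \ref{thm:unstable} $(ii)$.} The function $f$ is now fixed, and $\eps$ will denote a new small parameter. Since $f$ is globally Lipschitz on $\C$, equation \eqref{eq:NLS} is globally well posed in $H^1$ and preserves mass, energy and radial symmetry \cite{C03}.

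Write $m:=m_j$ and $[\alpha,\beta]:=\Lambda_j$. We shall find $c_*>0$ such that, for every $\mu_0\in(\alpha,\beta)$, there are solutions starting arbitrarily close to $v_{\mu_0}$ with $d(\psi(t),v_{\mu_0})\ge c_*$ for some $t>0$. As $c_*$ does not depend on $\mu_0$, this proves the instability of $v_\alpha$ and $v_\beta$ as well. All constants below are uniform for frequencies in $[\alpha,\beta]$.

\smallskip
{\it Step 1: the linearized operators.} For $\mu\in[\alpha,\beta]$ put $v:=v_\mu$, $\phi:=\partial_\mu v_\mu$ and
\[
L_+:=-\Delta+\mu-f'(v),\qquad L_-:=-\Delta+\mu-f(v)/v .
\]
Then $L_+\phi=-v$, and $\langle\phi,v\rangle=0$ because the mass is constant along the arc. Define $\chi:=v\omega$, where $\omega(0)=0$ and
\[
r^{N-1}v^2\omega'=\int_r^\infty v\phi\,s^{N-1}ds=-\int_0^rv\phi\,s^{N-1}ds .
\]
Then $L_-\chi=\phi$ and $\kappa:=\langle\chi,\phi\rangle=\|v\omega'\|_2^2\ge c$. By Lemma \ref{lem:branch} $(ii)$,
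\begin{equation}\label{eq:weights}
|\phi|+|\partial_\mu\phi|+|\chi|+|\chi'|+|\partial_\mu\chi|\le C(1+r)^3v .
\end{equation}

The operator $L_-$ is nonnegative with kernel $\R v$. Since $v$ is a minimizer, $L_+$ is nonnegative on $v^\perp$. If a radial $\xi\perp v$ satisfies $\langle L_+\xi,\xi\rangle=0$, then $L_+\xi\in\R v$, and so $\xi\in\R\phi$ by Lemma \ref{lem:branch} $(i)$. Both operators have essential spectrum $[\mu,\infty)$, and $\langle\chi,\phi\rangle\ne0$. Therefore, for real radial $\xi$ and $\eta$ with
\begin{equation}\label{eq:orth}
\langle\xi,\chi\rangle=\langle\eta,v\rangle=0,
\end{equation}
the function $w:=\xi+i\eta$ satisfies
\begin{equation}\label{eq:coercive}
\langle L_+\xi,\xi\rangle+\langle L_-\eta,\eta\rangle\ge c\|w\|_{H^1}^2-C\langle\xi,v\rangle^2 .
\end{equation}

Let $\mathcal N:=f(v+w)-f(v)-f'(v)\xi-i\eta f(v)/v$ and $q:=\min\{p,2\}$. The differential $Df$ is H\"older continuous on $\C$ with exponent $q-1$, and $|D^2f(z)|\le C|z|^{q-2}$. Using the first property where $|w|>v/2$ and the second one elsewhere, we get $|\mathcal N|\le Cv^{q-2}|w|^2$. Since $q>1$, \eqref{eq:weights} gives
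\begin{equation}\label{eq:N}
\int_{\R^N}|\mathcal N|\,(v+|\phi|+|\chi|)\,dx\le C\|w\|_2^2 .
\end{equation}

\smallskip
{\it Step 2: modulation.} Suppose that $\mu_0\le(\alpha+\beta)/2$, and let $\psi$ solve \eqref{eq:NLS} with
\[
\psi(0)=v_{\mu_0}+i\eps\phi_{\mu_0},\qquad\eps>0 .
\]
If $\mu_0>(\alpha+\beta)/2$ one takes $v_{\mu_0}-i\eps\phi_{\mu_0}$, and the same argument gives a drift to the left. The mass of $\psi$ is $m+O(\eps^2)$ and its energy is $E_m+O(\eps^2)$. We write
\[
\psi(t)=e^{i\theta(t)}\big(v_{\mu(t)}+w(t)\big),\qquad w=\xi+i\eta,
\]
where $\theta(0)=0$, $\mu(0)=\mu_0$, and \eqref{eq:orth} holds with $\mu=\mu(t)$. At $w=0$, the Jacobian matrix of the conditions \eqref{eq:orth} with respect to $(\mu,\theta)$ is $\operatorname{diag}(-\kappa,-m)$. As $\psi\in C(\R,H^1)\cap C^1(\R,H^{-1})$, this decomposition exists with $\theta,\mu\in C^1$ as long as $\mu(t)\in(\alpha,\beta)$ and $w$ is small.

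On that time interval, the conservation laws and the identity $J_\mu(v_\mu)=E_m+\frac12\mu m$ give
\begin{gather*}
2\langle\xi,v\rangle+\|w\|_2^2=O(\eps^2),\\
\tfrac12\langle L_+\xi,\xi\rangle+\tfrac12\langle L_-\eta,\eta\rangle+O(\|w\|_{H^1}^{q+1})=J_\mu(\psi)-J_\mu(v_\mu)=O(\eps^2).
\end{gather*}
By \eqref{eq:coercive} we deduce
\begin{equation}\label{eq:small}
\|w\|_{H^1}\le C\eps,\qquad|\langle\xi,v\rangle|\le C\eps^2 .
\end{equation}
So the decomposition persists as long as $\mu(t)$ stays in a compact subset of $(\alpha,\beta)$.

\smallskip
{\it Step 3: the drift.} With $\gamma:=\dot\theta-\mu$, equation \eqref{eq:NLS} reads
\begin{align}
\eta_t&=-\gamma(v+\xi)-L_+\xi+\operatorname{Re}\mathcal N,\label{eq:eta}\\
\xi_t&=-\dot\mu\phi+\gamma\eta+L_-\eta-\operatorname{Im}\mathcal N.\label{eq:xi}
\end{align}
Set $\Pi:=\langle\eta,\phi\rangle$. By \eqref{eq:orth}, $\langle\eta_t,v\rangle=-\dot\mu\,\Pi$ and $\langle\xi_t,\chi\rangle=-\dot\mu\langle\xi,\partial_\mu\chi\rangle$. We pair \eqref{eq:eta} with $v$ and \eqref{eq:xi} with $\chi$, and use \eqref{eq:N} and \eqref{eq:small}. This yields
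\[
m\gamma=O\big(\eps+\eps|\gamma|+\eps|\dot\mu|\big),\qquad\kappa\dot\mu=\Pi+O\big(\eps^2+\eps|\gamma|+\eps|\dot\mu|\big).
\]
Hence $|\gamma|+|\dot\mu|\le C\eps$ and $\kappa\dot\mu=\Pi+O(\eps^2)$. Next we pair \eqref{eq:eta} with $\phi$. Because $\langle v,\phi\rangle=0$ and $L_+\phi=-v$, no term of order $\eps$ remains:
\[
\dot\Pi=\dot\mu\langle\eta,\partial_\mu\phi\rangle-\gamma\langle\xi,\phi\rangle+\langle\xi,v\rangle+\langle\operatorname{Re}\mathcal N,\phi\rangle=O(\eps^2).
\]
Since $\Pi(0)=\eps\|\phi_{\mu_0}\|_2^2$, there are $c_1,c_2>0$ such that, for small $\eps$,
\[
c_2\eps\le\dot\mu(t)\le C\eps\qquad\text{for }0\le t\le c_1/\eps,
\]
as long as the decomposition holds. We decrease $c_1$ so that $Cc_1<(\beta-\alpha)/2$. Then $\mu(t)$ stays in $[\mu_0,\mu_0+Cc_1]\subset(\alpha,\beta)$, and the decomposition does hold up to $t_\eps:=c_1/\eps$. Therefore $\mu(t_\eps)-\mu_0\ge c_1c_2$.

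By compactness there is $c_*>0$ such that $d(v_\mu,v_{\mu'})\ge2c_*$ whenever $\mu,\mu'\in[\alpha,\beta]$ and $|\mu-\mu'|\ge c_1c_2$. In view of \eqref{eq:small},
\[
d(\psi(t_\eps),v_{\mu_0})\ge2c_*-C\eps\ge c_*
\]
for all small $\eps$. This completes the proof. \qed

\end{document}
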